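\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\def\eps{\varepsilon}
\def\pt{\partial}
\def\Th{\Theta}
\def\Gm{\Gamma}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\calC{{\cal C}}
\def\calD{{\cal D}}
\def\calE{{\cal E}}
\def\calG{{\cal G}}
\def\const{\mathrm{const}}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{The chaotic sea in domains of separatrix crossings in slow-fast Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let an analytic Hamiltonian with one degree of freedom depend periodically on the slow time $\eps t$, and let the frozen system have a figure-eight separatrix. The separatrix sweeps a domain whose area does not depend on $\eps$. Suppose that the random walk of the adiabatic invariant given by the classical capture probabilities is ergodic, and that an explicit integral measuring its irreversibility is not zero. Under twist and generality conditions we prove that, for every small $\eps$, a single ergodic component with non-zero Lyapunov exponents fills this domain up to a set of area $o(1)$. Its entropy per period is asymptotic to an explicit multiple of $\ln\ln(1/\eps)$. In particular, the total area of the stability islands of all periods tends to zero, in contrast with the symmetric case.
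\end{abstract}

\section{Introduction}

Fast oscillations controlled by slowly varying parameters arise in plasma physics, hydrodynamics and celestial mechanics \cite{AKN}. The basic model has one fast degree of freedom and a Hamiltonian that is periodic in the slow time $\tau=\eps t$. Away from the separatrices of the frozen system, the area inside the frozen trajectory is an adiabatic invariant. By Arnold's theorem \cite{Arn63}, most of this part of the phase space is filled with invariant tori.

A pulsating separatrix sweeps a domain of area of order 1, the domain of separatrix crossings. At each crossing the adiabatic invariant has a quasi-random jump \cite{T,CET,N86}, and capture into the different parts of the phase plane is described by probabilities \cite{Arn63,N17}. In computations the domain appears as one chaotic sea, and no stability island in it has area larger than $O(\eps)$ \cite{EE}.

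This appearance can be misleading. Neishtadt, Sidorenko and Treschev \cite{NST97} proved that, if the two separatrix loops have equal areas, the domain contains of order $1/\eps$ islands whose total area stays away from zero. Neishtadt, Sim\'o, Treschev and Vasiliev \cite{NSTV} extended this to two degrees of freedom. Without the symmetry that construction breaks down \cite{NV07}. These results leave open whether the sea exists, since islands of long period might fill the domain.

The main result of this paper is that the sea does exist in the non-symmetric, irreversible case. Under the conditions of Section~\ref{results}, one ergodic component with a positive Lyapunov exponent occupies all of the domain except a part whose area tends to zero. This holds for every sufficiently small $\eps$. We add no noise and do not perturb the system (cf. \cite{BXY,BT}).

The proof builds on the recent proof by OpenAI \cite{OAI} that the standard map with a large parameter has positive metric entropy, and on its quantitative version by Slijep\v cevi\'c \cite{Sl}. From these papers we take the following ideas:
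\begin{itemize}
\item cancellations of expansion are excluded by tests at matched scales and a covering argument;
\item events at the two ends of a strongly expanding segment are almost independent;
\item a concave function of the loss of expansion is summed over the scales.
\end{itemize}
Their theorems do not apply to our problem. Our return map has unbounded derivatives, and its known asymptotic formulas \cite{N86,CS,NV05} are not precise enough. More seriously, its phase space consists of about $1/\eps$ cells, each playing the role of the torus of the standard map, so independence requires mixing between the cells. We derive this mixing from irreversibility. It takes $O(\ln(1/\eps))$ crossings, and this is just short of the time over which a typical trajectory stays uniformly hyperbolic. All the estimates that we need of these kinds are proved below.

\section{Formulation of the results}\label{results}

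Consider the system
\begin{equation}\label{sys}
\dot p=-\frac{\pt H}{\pt q},\qquad \dot q=\frac{\pt H}{\pt p},\qquad \dot\tau=\eps ,
\end{equation}
where $H(p,q,\tau)$ is real analytic and 1-periodic in $\tau$. Let $F_\eps$ be its period map on the plane $\tau=0$. For each $\tau$ let $H$ tend to $+\infty$ at infinity and have three critical points, all non-degenerate: two minima and a saddle. The separatrix bounds two loops $G_1,G_2$, each of which returns to itself after a period. The outer domain is $G_3$.

Let $E$ be the difference between $H$ and its value at the saddle. Let $I_\nu(E,\tau)$ be the area inside a frozen trajectory in $G_\nu$; its period is $T_\nu=\pt I_\nu/\pt E$. Put $S_\nu(\tau)=I_\nu(0,\tau)$ and $\Th_\nu=dS_\nu/d\tau$, so that $S_3=S_1+S_2$. The {\it domain of separatrix crossings} $D$ consists of the points of the plane $\tau=0$ at which $\min S_\nu<I_\nu<\max S_\nu$. Its area is
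$$
|D|=\max S_3-\min S_1-\min S_2 .
$$
We make the following assumptions.

A) The functions $\Th_1,\Th_2$ have no common zeros. The zeros of $\Th_1$, $\Th_2$, $\Th_3$ and $\Th_1-\Th_2$ are simple.

B) $\pt T_\nu/\pt E\ne0$ on the closed trajectories with $\min S_\nu\le I_\nu\le\max S_\nu$.

The three domains grow at the rates $\rho_1=\Th_1$, $\rho_2=\Th_2$, $\rho_3=-\Th_3$. A {\it crossing} from $G_\nu$ to $G_\mu$ is a triple $b=(\tau,\nu,\mu)$ with $\rho_\nu(\tau)<0<\rho_\mu(\tau)$. Its {\it type} is $(\nu,\mu)$, and its flux is $\sigma(b)=\min(|\Th_\nu|,|\Th_\mu|)$. Put
$$
Q=\int_0^1\max_\nu|\Th_\nu|\,d\tau,\qquad
\chi=\int_0^1\sum_{\nu=1}^3\rho_\nu\ln|\rho_\nu|\,d\tau .
$$
In the adiabatic approximation the phase point keeps the value $I_\mu=S_\mu(\tau)$ after the crossing $b$. It returns to the separatrix at the first time $\tau'=g(\tau)>\tau$ with $S_\mu(\tau')=S_\mu(\tau)$. There it makes one of the at most two possible crossings $b'$ out of $G_\mu$, with probability $\pi(b')=\sigma(b')/|\Th_\mu(\tau')|$. We call this Markov chain the {\it adiabatic chain}. Since $g'(\tau)=\Th_\mu(\tau)/\Th_\mu(\tau')$, the probability measure $\sigma\,d\tau/Q$ is stationary.

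C) The adiabatic chain is ergodic with respect to this measure, and $\chi\neq0$.

\medskip
{\bf Theorem.} {\it Assume A), B), C) and the generality conditions {\bf H1}, {\bf H2} of Section~\ref{adiabatic}. Then for every sufficiently small $\eps$ there is an $F_\eps$-invariant set $\Omega_\eps$ with the following properties.

1. The area of the symmetric difference of $\Omega_\eps$ and $D$ tends to $0$ as $\eps\to0$.

2. The map $F_\eps$ is ergodic on $\Omega_\eps$ with respect to area.

3. Its Lyapunov exponents on $\Omega_\eps$ are $\pm\lambda_\eps$, where
$$
\lambda_\eps=\left(\frac{Q}{|D|}+o(1)\right)\ln\ln\frac1\eps .
$$}

{\bf Corollary.} {\it The metric entropy of $F_\eps$ on $\Omega_\eps$ with normalized area equals $\lambda_\eps>0$. The union of all invariant open sets of area less than $|D|/2$ meets $D$ in a set of area $o(1)$. In particular, the stability islands of all periods together occupy a vanishing part of $D$.}

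\medskip
The first assertion is Pesin's formula \cite{Pes}. The second follows from 1 and 2.

\medskip
{\bf Remark.} Time reversal changes the sign of $\chi$ and preserves the other assumptions, so from now on we take $\chi<0$. The theorem does not cover symmetric systems, or systems that are reversible in the slow time. In both cases $\chi=0$. We obtain no rate for the terms $o(1)$.

\medskip
Throughout, $L=\ln(1/\eps)$. The letters $C,c$ denote positive constants independent of $\eps$.

\section{Adiabatic approximation}\label{adiabatic}

Let $Z$ be the finite set of times at which some $S_\nu$ takes a value that it also takes at a zero of $\Th_1\Th_2\Th_3$. Put $d=d(\tau)=\mathrm{dist}(\tau,Z)$. Near the separatrix
\begin{equation}\label{area}
I_\nu=-a_\nu E\ln|E|\,(1+O(E))+(\text{an analytic function}),\qquad a_1=a_2=a,\quad a_3=2a,
\end{equation}
where the term $O(E)$ is analytic and $1/a(\tau)$ is the positive eigenvalue of the saddle.

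Between two crossings the point $(\tau,E)$ moves along an {\it arc} of a level curve of $I=I_\mu$. Define $\theta$ on the arc by $d\tau/d\theta=\pt I/\pt E$ and $dE/d\theta=-\pt I/\pt\tau$, with $\theta=0$ at the start. Thus $\theta/\eps$ counts the fast turns. The total increment of $\theta$ and its derivative are
$$
\Phi(I)=\int\frac{d\tau}{T_\mu},\qquad \gamma=\Phi'(I)=-\int\frac{\pt T_\mu}{\pt E}\frac{d\tau}{T_\mu^3}.
$$
Suppose that one end of the arc is at distance $d$ from $Z$. Then $I$ is at distance at least $cd^2$ from the critical values of $S_\mu$, and all $|\Th_\nu|\ge cd^2$ at both ends. Moreover $|E|\ge d^C$, except on two end pieces along which $|\pt I/\pt\tau|\ge cd^2$. Integrate with respect to $E$ on these pieces and with respect to $\tau$ on the rest. This shows that $\Phi$ and $\theta$ are holomorphic in $I$ and are $O(d^{-C})$ on a disc of radius $d^C$. Hence the area-preserving change $(\tau,E)\mapsto(\theta,I)$ is holomorphic within distance $|E|d^C$ of a point of the arc. Its first and second derivatives are $O(d^{-C}l)$ and $O(d^{-C}l^2/|E|)$, where $l=1+|\ln|E||$.

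For a crossing $b=(\tau,\nu,\mu)$ put $\Gm^-=\gamma\Th_\nu(\tau)$, with $\gamma$ taken on the incoming arc, and $\Gm^+=\gamma\Th_\mu(\tau)$, with $\gamma$ taken on the outgoing arc. By B) the integrand of $\gamma$ has constant sign. The end piece adjacent to $b$ contributes at least $c|\Th|^{-1}\int_0^{d^C}dE/(E\ln^2E)$. Therefore
\begin{equation}\label{twist}
c/|\ln d|\le|\Gm^\pm|\le d^{-C}.
\end{equation}
We call the zeros of $\Th_1-\Th_2$ {\it symmetric times}. The generality conditions concern only these finitely many times.

{\bf H1.} No symmetric time belongs to $Z$, and no arc joins two symmetric times.

{\bf H2.} For the crossings at symmetric times, $\Gm^+/\Gm^-$ is irrational.

\medskip
{\bf Example.} Let $H=p^2/2+q^4/4-\alpha q^2/2+\beta q$ with $(\alpha,\beta)$ near $(1,0)$. There $(S_1,S_2)$ are coordinates on the parameter plane, so we may prescribe any small closed analytic curve $(S_1(\tau),S_2(\tau))$. For a small curve B) follows from (\ref{area}). Assumption A) holds if the curvature is positive.

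An invariant set of the chain is a subset of the curve that is invariant under the three involutions preserving $S_1,S_2,S_3$. So the chain is ergodic if the product of two of them has an irrational rotation number \cite{Her}. Next, $\chi$ is a linear functional of the radius of curvature, regarded as a function of the tangent direction. Its kernel changes sign six times, so it is not a first harmonic, and $\chi\ne0$ for a generic closed curve. A generic ellipse satisfies {\bf H1}, and the rotation number is not constant on ellipses. Hence a small generic perturbation of a family of ellipses contains curves that satisfy A), C) and {\bf H1}. These properties survive homotheties and changes of parametrization. The latter change the two integrals $\gamma$ independently, so they give {\bf H2}. Thus all the assumptions can be satisfied.

\medskip
For a path $b_0,b_1,\dots$ of the chain put $d_j=d(\tau_j)$ and $\Pi_{i,j}=\prod_{i\le k<j}|g'(\tau_k)|$. The sequence of types is the {\it word} of the path. A path is {\it stable} if all $d_j\ge L^{-2}$ and all $\Pi_{i,j}\le\eps^{-1/10}$. Fix $C_0$ so large that the derivatives of $g'$, $\ln|g'|$ and $\ln\pi$, and the bounds of the form $d^{-C}$ in Section~\ref{returnmap}, are $O(d^{-C_0})$. Put $N=\lceil 2QL/|\chi|\rceil$. For a constant $B$ consider the conditions
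\begin{gather}
\sum_{j=0}^N\Pi_{0,j}d_j^{-C_0}\le B,\qquad \Pi_{0,N}\le B\eps;\label{start}\\
\sum_{j=0}^{N-1}\Pi_{j+1,N}d_j^{-C_0}\le B,\qquad d_N\ge1/B,\qquad|\Th_1(\tau_N)-\Th_2(\tau_N)|\ge1/B.\label{end}
\end{gather}

\begin{lemma}\label{chain}
(a) A stationary path of length $O(L)$ is stable with probability $1-o(1)$. A sequence with the same word, whose initial error and errors at each step are $O(\eps L^C)$, stays within $\eps^{4/5}$ of a stable path. If the error at step $j$ is $O(\eps Ld_j^{-C_0})$ and (\ref{start}), (\ref{end}) hold, the deviation at step $N$ is at most $C(B)\eps L$.

(b) The lower limit, as $\eps\to0$, of the probability of (\ref{start}), (\ref{end}) tends to $1$ as $B\to\infty$. There is $B_0$ such that for every $p_0>0$ there is $m_1$ with the following property. For small $\eps$, with probability at least $1-p_0/2$, at least half of the first $m_1$ shifts of the path satisfy (\ref{start}), (\ref{end}) with $B=B_0$.

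(c) Under (\ref{start}), a change of $\tau_0$ by $r\le c/B$ multiplies the probability of the word by $1+O(Br)$ and changes $\tau_N$ by $O(\eps)$. For every $b_0$ and every interval $\Delta$, the probability that (\ref{start}) holds and $\tau_N\in\Delta$ is at most $C(B)(|\Delta|+\eps)$.
\end{lemma}

\begin{proof}
The functions $\ln d$ and $\ln|g'|$ are integrable, and the mean of $\ln|g'|$ is $\chi/Q<0$. By the ergodic theorem, $\ln\Pi_{0,j}=j\chi/Q+o(j)$ and $\ln d_j=o(j)$ almost surely, and likewise in the past. Also, $d_j<L^{-2}$ has probability $O(L^{-2})$. This gives stability. The deviations in (a) obey the linearized recurrence up to a negligible quadratic term, which gives the two bounds.

The series obtained by extending the sum in (\ref{start}) to the whole future, and the sum in (\ref{end}) to the whole past, converge almost surely. Moreover $\Pi_{0,N}\le\eps$ with probability $1-o(1)$. This gives the first part of (b). Choose $B_0$ so that each of the two extended conditions has probability at least $0.9$. The ergodic theorem, applied to each of them, gives the second part.

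In (c), induction shows that $\tau_j$ changes by at most $2r\Pi_{0,j}$. So the changes of $\ln|g'|$ and $\ln\pi$ add up to $O(Br)$. Every word in question therefore takes an interval of length $c/B$ into an $O(\eps)$-neighbourhood of $\Delta$, with at least half of its original probability. Integrate over this interval and use stationarity.
\end{proof}

\section{Description of the separatrix crossing}\label{crossing}

By B) and Arnold's theorem \cite{Arn63}, there is a compact invariant region $W_\eps$, bounded by three invariant tori, whose section $\tau=0$ tends to $\overline D$. We let it tend to $\overline D$ so slowly that it contains the $\eps^{1/2}$-neighbourhood of the separatrix. We work in $W_\eps$.

For $\nu=1,2$ take a gradient line of $H$ that crosses the boundary of $G_\nu$ away from the saddle and depends analytically and periodically on $\tau$. This gives two surfaces of section. An intersection of a trajectory with one of them is called a {\it hit}.

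\begin{lemma}\label{sep}
On each section there is a coordinate $h=E+O(\eps)$ with the following properties. Let $|h|\ge\eps^2$ and $l=1+|\ln|h||$. The next hit is on the same section if $h<0$, and on the other one if $h>0$. If its section is $\nu'$, then
\begin{equation}\label{one}
\begin{aligned}
\tau'&=\tau+\eps(-U_1\ln|h|+U_2)+O(\eps^2l^2),\\
h'&=h+\eps(U_3h\ln|h|+U_4)+O(\eps^2l^2).
\end{aligned}
\end{equation}
Here the $U_i(\tau,h)$ are analytic up to $h=0$, with $U_1(\tau,0)=a$ and $U_4(\tau,0)=-\Th_{\nu'}$. The formulas remain valid, with holomorphic remainders, under complex changes of $h$ by $c|h|$ and of $\tau$ by $c/L$. For $|h|\ge\eps^{3/4}$ a full turn is given by
\begin{equation}\label{turn}
\tau'=\tau+\eps\frac{\pt I}{\pt E}(h,\tau)+O(\eps^2/|h|),\qquad
h'=h-\eps\frac{\pt I}{\pt\tau}(h,\tau)+O(\eps^2l^2).
\end{equation}
\end{lemma}

\begin{proof}
Away from $h=0$ this is regular perturbation theory. Near the saddle take Moser's coordinates \cite{Mos}, in which $E={\cal H}_0(\xi\eta,\tau)$. Their dependence on $\tau$ adds a term $O(\eps)$ to the Hamiltonian. The homological equation is solved by dividing the coefficient of $\xi^i\eta^j$ by $(i-j){\cal H}_0'$. So for any $m$ we can reduce the Hamiltonian to ${\cal H}(\xi\eta,\tau,\eps)+O(\eps^m)$.

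First drop the remainder. Then $\xi\eta$ is conserved, and the time $t$ of passage from $|\eta|=r$ to $|\xi|=r$ satisfies
$$
\int_0^t{\cal H}'(\xi\eta,\tau+\eps t',\eps)\,dt'=\ln(r^2/|\xi\eta|).
$$
Let $h$ be $E$ minus its value, at the same $\tau$, on the trajectory that enters with $\xi\eta=0$. Then $\xi\eta/h$ is analytic and non-zero. The motion outside the neighbourhood of the saddle takes a bounded time. Hence $(\tau',h')$ is an analytic function of $\tau$, $h$, $\eps$ and $\eps\ln|h|$. Moreover, $h'$ is ${\cal H}_0(\xi\eta,\tau')(1+O(\eps))$ plus a function of $\tau',\eps,\nu'$ only. Taylor's formula gives (\ref{one}), with $U_4(\tau,0)$ depending only on $\nu'$.

The passage time is $O(L)$, so the dropped remainder contributes $O(\eps^{m-C})$, for complex data as well. Finally, for fixed $h\neq0$ the first-order terms of a full turn are the classical ones, $\eps T$ and $-\eps\,\pt I/\pt\tau$. This gives (\ref{turn}) and the values of $U_1,U_4$.
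\end{proof}

Put $e=h/\eps$. In the principal approximation a hit replaces $e$ by $e-\Th_{\nu'}$. So a crossing of type $(\nu,\mu)$ produces a two-sided sequence of energies $e_k$. During motion in $G_1$ or $G_2$ the terms are negative and form one arithmetic progression. During motion in $G_3$ they are positive and form two progressions with step $|\Th_3|$, shifted by $\Th_1$ modulo $\Th_3$.

Let $e=e_0$ be the last positive term if $\nu=3$, the first positive term if $\mu=3$, and the only positive term otherwise. In these three cases $e$ ranges over
$$
(\max(0,-\Th_{3-\mu}),\Th_\mu),\qquad(\max(0,\Th_{3-\nu}),|\Th_\nu|),\qquad(0,\sigma).
$$
Each interval has length $\sigma(b)$, and at each of its ends one of the $e_k$ vanishes. Write $e=e_{\min}+\sigma x$ with $0<x<1$, and put $s=s(x)=\min(x,1-x)$. The variable $x$ is the pseudo-phase. The intervals of the crossings out of a given $G_\nu$, referred to one section, partition the circle of values of $e$ modulo $\Th_\nu$.

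Let $\Sigma$ be the set of hits $(b,x)$ of this kind with $d,s>L^{-10}$, and let $M:\Sigma\to\Sigma$ be the first return map. The invariant flux measure on the sections is $(1+O(\eps))\,d\tau\,dh/\eps$. On $\Sigma$ it equals $(1+O(\eps))\,\sigma\,d\tau\,dx$ and has total mass $Q+o(1)$. We denote its normalization by $\PP$, and the expectation by $\EE$.

\section{The return map}\label{returnmap}

\subsection{Asymptotic formulas}

Let $\calD$ be the union of the complex discs of radius $c\,s(x)$ about the real points $x$ with $s(x)\ge L^{-11}$.

\begin{lemma}\label{return}
Let $b=(\tau,\nu,\mu)$ with $d(\tau)\ge L^{-10}$. Let $b'$ be a possible next crossing, $\tau'=g(\tau)$, $\Th=\Th_\mu(\tau)$ and $\Th'=\Th_\mu(\tau')$. A trajectory that makes the crossing $b$ at time $\tau+\eps y$, $|y|\le L^C$, with pseudo-phase $x$ makes the crossing $b'$ at time $\tau'+\eps y'$ with pseudo-phase $x'$, where
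\begin{align}
\Th'(y'-\psi^-_{b'}(x'))&=\Th(y+\psi^+_b(x))+c_1+O(\eps^{1/4}),\label{act}\\
\frac{\sigma(b')}{\Th'}x'+n&=\frac{\sigma(b)}{\Th}x+\gamma\Th(y+\psi^+_b(x))+c_2+O(\eps^{1/4}),\quad n\in\mathbb Z.\label{phase}
\end{align}
This holds whenever $x,x'\in\calD$, and the remainders are holomorphic. The constants $c_1=O(Ld^{-C})$ and $c_2$ do not depend on $x,y$. The constants $c_2$ for the possible $b'$ correspond to the partition of the circle described above. Further, $\psi^\pm_b=O(L)$ and
\begin{equation}\label{kick}
\begin{gathered}
(\psi_b^-+\psi_b^+)'=\kappa_b+f_b(x),\qquad
|\kappa_b|=aL\frac{|\Th_1-\Th_2|}{\max_\nu|\Th_\nu|},\\
f_b'=a\sum_{k\in\mathbb Z}\frac{\sigma^2}{e_k^2}\asymp\frac1{s^2},\qquad f_b(1/2)=O(|\ln d|),
\end{gathered}
\end{equation}
where $f_b$ does not depend on $\eps$.
\end{lemma}

\begin{proof}
Divide the arc at $|h|\asymp\eps^{2/3}$ into two inner parts and an outer part.

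In the outer part, by (\ref{turn}) and Section~\ref{adiabatic}, a turn has the form
$$
(I,\theta)\mapsto(I,\theta+\eps)+O(\eps^2L^C/|h|),
$$
and the error in $I$ is $O(\eps^2/|h|)$. By Cauchy's estimate the error has Lipschitz constant $O(\eps^2L^C/h^2)$. These constants add up to $O(\eps^{1/3}L^C)$. So two real or complex trajectories whose coordinates $(I,\theta)$ differ by $O(\eps L^C)$ keep this difference up to $O(\eps^{4/3}L^C)$. Their common drift in $I$ is $O(\eps Ld^{-C})$.

An inner part contains $O(\eps^{-1/3}L^C)$ turns. By (\ref{one}), the values of $h/\eps$ differ from the $e_k$ by $O(\eps^{1/3}L^C)$, while $|e_k|\ge L^{-C}$. Let $\tilde e$ be the last term in the outgoing part. At that hit, up to $O(\eps^{1/3}L^C)$,
$$
\frac\theta\eps=-\frac{\tilde e}\Th,\qquad
\frac{I-S_\mu(\tau)}{\eps\Th}=y+\sum_k\bigl[a(L-\ln|e_k|)+U_2\bigr]+\frac1\Th\int_0^{\tilde e}T_\mu(\eps e',\tau)\,de'.
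$$
The last two terms are a Riemann sum minus the corresponding integral, so their sum is $O(Ld^{-C})$. It changes by $O(\eps^{1/3}L^C)$ if the number of turns changes by $O(L^C)$. Up to the same error, its derivative with respect to $e$ is
$$
\frac{a_\mu L+\const}{\Th}-a\lim_{|\tilde e|\to\infty}\Bigl[\sum_k\frac1{e_k}+\frac{a_\mu}{a\Th}\ln|\tilde e|\Bigr],
$$
with a bounded constant. Let $\psi^+_b$ be the primitive that vanishes at $x=1/2$. Treating the incoming part in reversed time defines $\psi^-$. Comparison of the values of $I$ at the two ends gives (\ref{act}). The increments of $\theta$ add up to $\Phi(I)$, and this gives (\ref{phase}).

It follows that $\kappa_b=\sigma L(a_\mu/\Th_\mu-a_\nu/\Th_\nu)$, which has the stated modulus in all three cases. The poles of $f_b$ lie outside $(0,1)$, include $0$ and $1$, and lie in three progressions with steps at least $1$. So $f_b'\asymp s^{-2}$ uniformly. At $x=1/2$ a progression with step $|\Th|$ contributes $O(1+\sigma|\ln|\Th||/|\Th|)$ to $f_b$.
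\end{proof}

We call a step of $M$ {\it tame} if it is given by Lemma~\ref{return} and $d,s\ge2L^{-10}$ at both ends. The other steps are {\it wild}. For fixed $x$ the right-hand side of (\ref{phase}) is linear in $y$ up to the remainder. Together with the stationarity of the chain, this shows that wild steps have probability $O(L^{-10})$.

For fixed $b'$ and $n$, equations (\ref{act}), (\ref{phase}) determine $y,y'$ as functions of $x,x'$. The resulting family of tame steps is called a {\it cell}. In a cell $\PP$ has the density $(1+O(\eps^{1/5}))\,\const\cdot\eps\sigma\sigma'/|\gamma\Th\Th'|$ with respect to $dx\,dx'$.

For a trajectory $z_j=M^jz_0=(b_j,x_j)$, let $K_j$ be the cell of the step from $z_{j-1}$ to $z_j$. We regard $z_j$ as the point $(x_{j-1},x_j)$ of $K_j$. Equating the two expressions for the time of crossing $j$, we get
\begin{equation}\label{rec}
V_j(x_j)=\alpha_jx_{j-1}+\beta_jx_{j+1}+\const+O(\eps^{1/5}),
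\end{equation}
where
\begin{gather*}
v_j=V_j'=\kappa_j+f_j(x_j)+\frac{\sigma_j}{\Th_\nu(\tau_j)\Gm_j^-}+\frac{\sigma_j}{\Th_\mu(\tau_j)\Gm_j^+},\\
\alpha_j=\frac{\sigma_{j-1}}{\Th_\nu(\tau_{j-1})\Gm_j^-},\qquad
\beta_j=\frac{\sigma_{j+1}}{\Th_\mu(\tau_{j+1})\Gm_j^+}.
\end{gather*}
The remainder has the same bound after two differentiations. We have $\sigma_j\beta_j=\sigma_{j+1}\alpha_{j+1}$ up to a negligible error. By (\ref{twist}), $L^{-C}\le|\alpha_j|,|\beta_j|\le C\ln L$.

On $\Sigma$ we use the coordinates $(e,Y)$, where $Y=\tau/\eps-\psi_b^-(x)$. In a cell they are affine functions of $(x_{j-1},x_j)$ up to $O(\eps^{1/5})$. To the same accuracy the invariant area form is
\begin{equation}\label{form}
de\wedge dY=\sigma_j\alpha_j\,dx_{j-1}\wedge dx_j .
\end{equation}

\subsection{Bounds for arbitrary steps}

Let $\calC$ be a compact set of pairs $(b,x)$, independent of $\eps$, on which $0<x<1$, $\tau\notin Z$ and $2\Th_1/\Th_3\notin\mathbb Z$. It contains no symmetric times, so $|\kappa_b|\asymp L$ on $\calC$. Its probability can be made arbitrarily close to 1. A crossing is {\it good} if it lies in $\calC$ and both adjacent steps are tame. Let $J\subset(0,1)$ be a segment of length at least $1/2$ whose interior contains all values of $x$ on $\calC$.

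Constant factors in estimates at good crossings, and the threshold for $\eps$, may depend on $\calC$. The constants in exponents of $L$, and the constants $\Lambda,\Lambda_1,\delta_0,A_0$ below, will not depend on $\calC$.

Let $r(z)\le1/L$ be the supremum of the radii $r$ such that the real $r$-ball about $z$ lies in $\Sigma$, and $M$ extends holomorphically to the complex ball with $\|DM\|\le1/r$. The function $r$ is 1-Lipschitz. Write $r=L^{-w}$, so that $w\ge1$. The determinant of $DM$ is close to 1. Hence $M$ near $z$, and $M^{-1}$ near $Mz$, have first and second derivatives at most $L^{Cw}$ on balls of radius $L^{-Cw}$.

\begin{lemma}\label{weights}
For a step between good crossings $w=1+o(1)$. For a tame step $w\le C$. The integral of $w$ over the wild steps tends to zero.
\end{lemma}

\begin{proof}
The first two statements follow from (\ref{rec}). For the third, assign a size to every hit. If $|h|\ge\eps^2$, the size is $\ln(1+C\eps/|h|)$. Otherwise it is $C(L+t)$, where $t$ is the time to the next hit. By (\ref{one}) and Gronwall's inequality, the size bounds the logarithm of the Lipschitz constant of the next-hit map, in the coordinates $(\tau,h)$, on a complex ball of radius $\eps^C\exp(-C\cdot\text{size})$. Hence
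$$
w\ln L\le C\Bigl(L+\sum\text{size}+\sum\ln^+\frac{\eps^3}{\mathrm{dist}(\cdot\,,\pt\Sigma)}\Bigr),
$$
where the sums run over the hits of the step. Over the wild steps the first and last terms have integral $o(1)$. By invariance of the flux measure, it remains to show that the integral of the size over all hits of wild steps is $O(1)$.

The hits with $|h|<\eps^2$ have measure $O(\eps)$. Two trajectories that enter the neighbourhood of the saddle at the same time diverge exponentially while they stay there. So the hits with time greater than $t$ have measure $O(e^{-ct}/\eps)$. The hits with $|h|<\eps^2$ therefore contribute $O(\eps L)$.

Among the other hits, those with $|h|\ge d^C$ contribute $O(\int|\ln d|\,d\tau)=O(1)$. Those with $d\le L^{-2}$, or with $|e|\le CL^{-10}$, contribute $O(1/L)$.

From any remaining hit, $|h|$ decreases in one direction of time by at least $c\eps L^{-2}$ per turn. This goes on until the trajectory reaches either an endpoint of the wild step or a hit with $|e|\le CL^{-10}$. These terminal hits have measure $O(L^{-10})$. The sizes of the hits leading to one of them add up to $O(L^3)$. So the remaining hits contribute $O(L^{-7})$.
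\end{proof}

\section{Trajectories with $O(L)$ crossings}\label{short}

\subsection{Regular crossings}

By (\ref{kick}), $v$ increases from $-\infty$ to $+\infty$ on $(0,1)$. Let $x_*$ be its zero and $s_*=s(x_*)$. Then $s_*\le C\ln L/(1+|\kappa|)$. A crossing is {\it regular} if the adjacent steps are tame and
$$
d\ge L^{-2},\qquad s\ge L^{-2},\qquad|x-x_*|\ge L^{-0.01}s_* .
$$
By A), the mean of $1/(1+|\kappa|)$ is $O(L^{-1}\ln L)$. Hence
\begin{equation}\label{irreg}
\PP(\text{crossing 0 is not regular})=O(L^{-1.01}\ln^2L)=o(1/L).
\end{equation}
Since $v'\asymp s^{-2}$, a regular crossing has $|v|\ge cL^{-0.01}\max(1/s,1/s_*)$. Therefore $V$ has a local inverse on an interval of radius $cL^{-0.02}$, and $|v'/v^2|\le CL^{0.02}$ there.

Call a crossing {\it weak} if $|\kappa|<L^{0.9}$. It is then close to a symmetric time, so by {\bf H1} its neighbours are not weak. For a regular crossing, $(|\alpha_j|+|\beta_j|)/|v_j|\le\lambda_j$, where $\lambda_j=L^{0.02}$ if the crossing is weak and $\lambda_j=L^{-0.8}$ otherwise.

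\begin{lemma}\label{dirichlet}
Let the crossings $0,\dots,n-1$ be regular, $n=O(L)$. Change $x_{-1}$ and $x_n$ within their cells by at most $L^{-0.1}$. Then the trajectory has a smooth continuation with the same cells, and
$$
|\pt x_j/\pt x_n|\le L^{0.03-0.3(n-1-j)},\qquad|\pt x_j/\pt x_{-1}|\le L^{0.03-0.3j}.
$$
For fixed $x_{-1}$ we have $dx_{j+1}/dx_j=(1+o(1))v_j/\beta_j$. Along a coordinate segment, the variations of the logarithms of these ratios add up to $o(1)$. If crossing $0$ is good, then $x_{-1}$ may be moved anywhere in $J$, and $\pt x_0/\pt x_{-1}=O(1/L)$. The same holds at the other end.
\end{lemma}

\begin{proof}
Apply the local inverses of the $V_j$ to (\ref{rec}). This gives a fixed point equation for the deviations $\delta x_j$. In the norm $\max|\delta x_j|/\sqrt{\lambda_j}$ its Lipschitz constant is at most $C\max\sqrt{\lambda_j\lambda_{j+1}}\le CL^{-0.39}$. The arguments of the inverses change by at most $L^{-0.06}$, which is admissible. At a good end the inverse is defined on an interval of length of order $L$, so a change of order 1 is admissible there. The linearized equation is still a contraction if the weights are multiplied by $L^{\pm0.3j}$. This gives the bounds for the derivatives.

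Put $r_j=(\beta_j/v_j)\,dx_{j+1}/dx_j$. Up to negligible errors,
$$
r_0=1,\qquad r_j=1-\frac{\alpha_j\beta_{j-1}}{v_jv_{j-1}r_{j-1}},
$$
and the fraction is $O(L^{-0.7})$. So $r_j=1+o(1)$, and the variations of the $r_j$ are bounded in sum by those of the $\ln|v_j|$. Finally $d\ln|v_j|=(v_j'/v_j^2)\,dV_j$. By the bounds already proved, these variations add up to $O(L^{-0.03})$.
\end{proof}

\subsection{Comparison with the adiabatic chain}

For each cell $K$ fix one of the crossings $\hat b(K)$ at which its steps end. Let $\widehat\PP_K$ be the law of the word of the adiabatic chain started at $\hat b(K)$.

\begin{lemma}\label{tv}
For words of length $n=O(L)$, the total variation distance between $\widehat\PP_{K_0}$ and the conditional law of the true word given $K_0$ tends to zero in probability.
\end{lemma}

\begin{proof}
At step $j$ we observe $K_0$, the word up to crossing $j$, and whether the crossings $0,\dots,j-20$ were regular. The first two items determine a path of the chain. We stop if an irregular crossing is observed, or if that path is undefined or is not stable up to $\tau_{j+1}$. Let $q_j$ be the conditional law of the next type and $\pi_j$ its law in the chain. Put $H_j=1-\sum\sqrt{q_j\pi_j}$ before the stop, and $H_j=0$ afterwards. We claim that
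\begin{equation}\label{hell}
\EE\sum_{j<n}H_j\to0 .
\end{equation}

This implies the lemma, by the usual argument with Hellinger integrals. Stop also just before $\sum H_j$ exceeds a number $\eta$, and continue after any stop by the rule of the chain. The product $\prod\sqrt{\pi_j/q_j}/(1-H_j)$ is a martingale with mean 1. So the Hellinger affinity between the resulting law and that of the chain is at least $1-\eta$, and their distance is at most $\sqrt{2\eta}$. By (\ref{hell}), (\ref{irreg}) and Lemma~\ref{chain}(a), the probability of a stop is at most $\sqrt{2\eta}+o(1)$. Now let $\eta\to0$.

To prove (\ref{hell}), foliate $K_0$ by the curves $x_{-1}=\const$. Divide $(0,1)$ into equal intervals of length between $L^{-0.1}/2$ and $L^{-0.1}$. If the crossings $0,\dots,j-1$ of a point are regular, then by Lemma~\ref{dirichlet} it lies on a {\it piece} of its curve along which $x_j$ runs through one of these intervals. The pieces are disjoint. The logarithm of the conditional density of $x_j$ on a piece has variation $o(1)$.

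Along a piece $x_i$ varies by at most $L^{1-0.3(j-i)}$, and $\tau_i$ by $O(\eps L^C)$. So the observed data are constant on it, unless some crossing $i\le j-20$ is that close to the boundary of the regular set. This event, and the event that a recent crossing is irregular, have probability $o(1/L)$. Since $H_j\le1$ is convex in $q_j$, it suffices to estimate the law of the next type on a piece.

The next type is determined by the right-hand side of (\ref{phase}) modulo 1. On a piece this quantity is
$$
\varphi=\Gm_j^+\bigl(V_j(x_j)-\alpha_jx_{j-1}\bigr)+\const ,
$$
up to a negligible error. Suppose first that crossing $j$ is not weak. Remove the points with $s\le C/|\kappa_j|$, which have relative measure $O(L^{-0.8})$. On the rest, $v_j$ is monotone and $|v_j|\asymp|\kappa_j|$. The term $\alpha_j\,dx_{j-1}/dx_j$ and its variation are $O(L^{0.03})$. So the density of $\varphi$ on the line has total variation $O(L^{0.1}/|\Gm_j^+\kappa_j|)=O(L^{-0.75})$. Thus $\varphi$ is uniform modulo 1 to this accuracy, and $|q_j-\pi_j|=O(L^{-0.75})$. The contribution to $\EE H_j$ is at most $CL^{-1.5}\,\EE(1/\min\pi_j)=O(L^{-1.5}\ln L)$, because $\min\pi_j\ge c\,d_{j+1}\ge cL^{-2}$.

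Now let crossing $j$ be weak. For $j=0$ this has probability $o(1)$, which is enough. For $j\ge1$ use the pieces at step $j-1$, where the crossing is not weak. Condition on the type of crossing $j$; by {\bf H1} all transition probabilities involved are bounded below. By the previous paragraph, up to an error $O(L^{-0.75})$ in total variation, $x_j$ is uniform and independent of the integer $k$ that numbers the cell $K_j$. The probabilities of the values of $k$ form a sequence of variation $O(L^{-0.75})$. By (\ref{act}), (\ref{phase}),
$$
\varphi=\Gm_j^+\bigl(V_j(x_j)-\alpha_jx_{j-1}\bigr)+(\Gm_j^+/\Gm_j^-)\,k+\const .
$$
For fixed $k$, the variable $x_{j-1}$ varies by $O(1/L)$. The preceding argument, applied to $x_j\in(0,1)$, gives $|q_j-\pi_j|\le C/|\kappa_j|+CL^{-0.75}$.

If $\kappa_j$ stays bounded, then $\Gm_j^+/\Gm_j^-$ tends to an irrational number by {\bf H2}. Summation by parts shows that the non-zero Fourier modes of $(\Gm_j^+/\Gm_j^-)k$ modulo 1 have means $o(1)$. Since $x_{j-1}$ varies by $o(1)$ on the piece, $|q_j-\pi_j|=o(1)$ in this case.

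Near the symmetric times $|\kappa_j|$ has density $O(1/L)$. So weak crossings contribute at most
$$
\frac CL\int_0^\infty\min\bigl(o(1),\kappa^{-2}\bigr)\,d\kappa+CL^{-1.5}=o(1/L).
$$
This proves (\ref{hell}).
\end{proof}

\subsection{Mixing between the cells}

A segment of a trajectory with cells $K_0,\dots,K_{N+1}$ is called {\it mixing} if:
\begin{itemize}
\item the crossings $0,\dots,N$ are regular, and the crossings $-1,0,N-1,N,N+1$ are good;
\item the path of the chain from $\hat b(K_0)$ with the same word up to step $N$ is stable and satisfies (\ref{start}), (\ref{end}) with $B=2B_0$;
\item the conditional probability of this word given $K_0$ is at most twice its probability under $\widehat\PP_{K_0}$.
\end{itemize}
By Lemma~\ref{dirichlet}, a mixing segment belongs to a family of trajectories parametrized by $(x_{-1},x_{N+1})\in J^2$. We call this family its {\it cylinder}. In these coordinates the density of $\PP$ on the cylinder is constant up to a factor $1+o(1)$. By local uniqueness, two cylinders are equal or disjoint.

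\begin{lemma}\label{mixing}
(a) There is $\Lambda$ such that, for any cells $K,K'$, the cylinders of the mixing segments from $K$ to $K'$ have total probability at most $\Lambda\,\PP(K)\PP(K')$.

(b) Let $\calG$ be the set of points for which the crossings $-3,\dots,3$ are good and at least half of the times $0,\dots,m_1-1$ start mixing segments. For every $p_0>0$ one can choose $m_1$ and $\calC$ so that $\PP(\calG)\ge1-p_0$ for small $\eps$.
\end{lemma}

\begin{proof}
(a) The constants in this part depend only on $H$ and $B_0$. Deleting the last step of a cylinder gives a family parametrized by $(x_{-1},x_N)\in J^2$. Since $K'$ is given and $x_{N+1}$ is monotone in $x_N\in J$, different cylinders give disjoint families. By (\ref{end}), $|\pt x_N/\pt x_{N+1}|\le C/L$. So the total probability is at most $(C/L)\,\PP(K)$ times the $\widehat\PP_K$-probability of the words that occur.

On $K'$ the time of crossing $N$ ranges over an interval of length $O(\eps L)$. By (\ref{act}), the true times satisfy $\tau_{j+1}=g(\tau_j)+O(\eps Ld_j^{-C_0})$. By Lemma~\ref{chain}(a), the paths of the chain with these words all end in an interval of length $O(\eps L)$. By Lemma~\ref{chain}(c), the words have probability $O(\eps L)$. It remains to note that $\PP(K')\ge c\eps$, since $d_N\ge c$.

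(b) Choose $m_1$ by Lemma~\ref{chain}(b). Then choose $\calC$ so that the at most $5m_1+7$ crossings concerned are all good with probability at least $1-p_0/4$. By Lemmas~\ref{chain}(a) and~\ref{tv}, the true times can be coupled with a stationary path so that they stay within $2\eps^{4/5}$ of it with probability $1-o(1)$. The paths restarted from the cells stay close to it as well. The remaining requirements hold with probability $1-o(1)$, by (\ref{irreg}) and Lemma~\ref{tv}.
\end{proof}

It is essential that $\Lambda$ does not depend on $p_0$.

\section{Loss of expansion}\label{loss}

Fix a small $p_0$ and the corresponding set $\calG$. Put $u(z)=\min(1,L^{CN}\mathrm{dist}(z,\calG))$ with a large $C$. If $u(z)<1$, the trajectory of $z$ closely follows a trajectory from $\calG$ and lies in the same cylinders. We call its crossings good, and its segments mixing, when the corresponding ones are; for this we enlarge $\calC$ slightly.

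Let $M_{i,j}$ be the derivative of $M^{j-i}$ at $z_i$, multiplied by the factor $1+o(1)$ that makes its determinant 1. Define the {\it cost} of step $k$, the {\it loss} of an interval, and its truncated relative loss by
$$
\omega_k=2w(z_k)-1+u(z_k),\qquad
\ell(i,j)=\sum_{i\le k<j}\omega_k-\log_L\|M_{i,j}\|,\qquad
X(i,j)=\min\Bigl(1,\frac{\ell(i,j)}{j-i}\Bigr).
$$
Replacing $r$ by $r/2$, we may assume $\|M_{k,k+1}\|\le L^{w(z_k)}$. Then the loss is superadditive, and $\ell(i,j)\ge\frac12\sum(\omega_k-1)\ge0$. In particular it increases with the interval.

Put $\calE_n=\EE\,\ell(0,n)/n$. We have
\begin{equation}\label{initial}
\calE_n\le Cp_0+o(1)\qquad\text{for }n\asymp L,
\end{equation}
with $C$ independent of $p_0$. Indeed, $\EE\,\omega_0\le1+Cp_0+o(1)$ by Lemma~\ref{weights}. With probability $1-o(1)$ all $n$ crossings are regular. By Lemma~\ref{dirichlet}, each good crossing then adds at least $1-o(1)$ to $\log_L|dx_n/dx_0|$, and each other crossing adds at least $-1$.

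Let $t$ be a unit vector at $z_0$ and $t_k=M_{0,k}t$. Its {\it defect} at step $k$ is
$$
\omega_k-\log_L(|t_{k+1}|/|t_k|)\ge w(z_k)-1+u(z_k).
$$
Fix a large constant $m_0$ and then a small constant $\delta_*$. A time $j>m_0$ is {\it hyperbolic} for $t$ if, for every $i<j$, the defects on $[i,j)$ add up to at most $\delta_*(j-i)$. By the Pliss lemma, the number of other times is at most $m_0+1$ plus $1/\delta_*$ times the total defect. These definitions, and the next lemma, also apply in reversed time.

\begin{lemma}\label{curves}
Let $j$ be hyperbolic for $t$. Put $z_k(\xi)=M^k(z_0+\xi t)$, $t^*=dx_j/d\xi|_{\xi=0}$ and $\eta=t^*\xi$. Then $|t^*|\asymp|t_j|$. For $k<j$, the function $z_k$ is holomorphic for $|\eta|\le L^{(j-k)/4}$, and $dz_k/d\xi=t_k+o(|t_k|)$ there. While $x_j\in\calD$, the derivative $dx_j/d\xi$ agrees, up to a relative error $O(\eps^{1/6})$, with a function $t^*(1+o(1))$ that is holomorphic for $|\eta|\le L^{1/4}$. In particular, the curve $z_j(\xi)$ contains a graph $x_{j-1}=G(x_j)$ over $J$ with $G'=O(1/L)$.
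\end{lemma}

\begin{proof}
The last $m_0+1$ defects are less than $1/2$. So these crossings are good and $t$ is expanded at each of them. Thus the $x_k$-component of $t_k$ dominates for $j-m_0\le k\le j$.

For $i<j$ we have $w(z_i)\le1+\delta_*(j-i)$ and $|\log_L(|t_j|/|t_i|)-(j-i)|\le\delta_*(j-i)$. Let $k\le j-m_0$, and suppose the claim holds before time $k$. Then $|z_i(\xi)-z_i|\le2|t_i\xi|\le L^{-Cw(z_i)}$ for $i<k$. Variation of constants gives
$$
\frac{|dz_k/d\xi-t_k|}{|t_k|}\le\frac4{|t_k|}\sum_{i<k}\|M_{i+1,k}\|\,L^{Cw(z_i)}|t_i|^2|\xi|
\le\sum_{i<k}L^{C-(j-i)/2}=o(1).
$$
For $j-m_0\le k<j$ the variable $x_k$ moves by $o(1)$, so $v_k=\kappa_k+O(1)$, and (\ref{rec}) continues the induction. At the last step, the required holomorphic function is the one given by (\ref{rec}) without its remainder.
\end{proof}

\subsection{Cancellations}

A time $i$ is {\it $r$-critical} if $\ell(i-r,i)\le\delta_0r$, $\ell(i,i+r)\le\delta_0r$, and some unit vector $\zeta$ satisfies $|M_{i,i\pm r}\zeta|\le2L^{-(1-\delta_0)r}$ for both signs.

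\begin{lemma}\label{cancel}
If the constant $\delta_0$ is small enough, then $\PP(0\text{ is $r$-critical})\le2^{-r}$ for small $\eps$ and all $r\ge C$.
\end{lemma}

\begin{proof}
Steps 1 and 4 follow \cite{OAI}. The obstruction in Step 3 is specific to separatrix crossings.

{\it Step 1: matched scales.} Let $t$ be a coordinate vector making an angle at least $\pi/4$ with $\zeta$. By preservation of area, its total defect on each side of 0 is at most $C\delta_0r$. The non-negative numbers $\omega_k+\log_L(|M_{0,k+1}\zeta|/|M_{0,k}\zeta|)$ have sum at most $C\delta_0r$ too.

Call $j$ usable if it is hyperbolic for $t$ and both kinds of defect are less than $1/2$ at the steps $j,j+1,j+2$. Make the same definition in the past. On each side, all but $C+C\delta_0r/\delta_*$ times are usable. The levels $\log_L|t_j|$ of usable times lie in $[0,(1+2\delta_0)r]$. They increase by at least $0.9$ from one usable time to the next, and by $1+o(1)$ if the times are adjacent. Hence, for small $\delta_0$, we can select $\lfloor r/10\rfloor$ pairs of usable times, one on each side, such that the levels in a pair differ by at most $0.51$ and both increase by at least 1 from pair to pair.

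There are at most $C4^r$ such selections. Fix one, and fix a unit segment $z_0+\xi t$. Let ${\cal S}$ be the set of $\xi$ for which 0 is $r$-critical and this selection is admissible.

{\it Step 2: a relation on ${\cal S}$.} Place the origin $\xi=0$ at a point of ${\cal S}$. Let $j$ be the forward time of a selected pair, and let $\xi\in{\cal S}$ have $|\eta|\le c$. Normalize its vector $\zeta$ by $\zeta\wedge t=1$, using the invariant area form. Write $\zeta=\zeta^0+R\,t$, where $\zeta^0$ is parallel to the other coordinate axis.

For each $k\le j$ choose a coordinate function at time $k$ on which $t_k$ has a component comparable with $|t_k|$. For the last $m_0$ times choose $x_k$. Let $R_k(\xi)$ be the value of $R$ for which this component of $M_{0,k}\zeta$ would vanish. The difference $R_{k+1}-R_k$ equals the exterior product of the two coordinate differentials, divided by the product of their values on $dz/d\xi$. By Lemma~\ref{curves}, it is holomorphic for $|\eta|\le L^{(j-k)/8}$ and bounded there by $L^{C(j-k)}|t^*|^{-2}$. For $k=j-1$ this is true up to a negligible error. By Cauchy's estimate there is a constant degree $n_*$ such that, for $|\eta|\le c$, the function $R_j$ differs from a polynomial of that degree by $O(L^{-5}|t^*|^{-2})$.

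Now write $t_k$ and $\zeta_k$ for the $x_k$-components of the two vectors at the point $\xi$. By (\ref{form}), $\sigma_j\alpha_j(\zeta_{j-1}t_j-\zeta_jt_{j-1})=1$. Together with the linearization of (\ref{rec}) this gives, up to negligible errors,
\begin{equation}\label{green}
R-R_j=\frac{\zeta_j}{t_j}=\frac1{\sigma_jt_j^2\,\bigl(v_j-\alpha_jt_{j-1}/t_j-\beta_j\zeta_{j+1}/\zeta_j\bigr)}.
\end{equation}
Since $j$ is usable at $\xi$, we have $|\zeta_{j+2}|\le|\zeta_{j+1}|$. Hence $\zeta_{j+1}/\zeta_j=\alpha_{j+1}/\kappa_{j+1}+O(L^{-2})$. The first term is a constant, once the type of crossing $j+1$ is fixed.

Expand (\ref{green}) in powers of $1/\kappa_j$. By Lemma~\ref{curves}, $t_j^{-2}$ is polynomial to the same accuracy as $R_j$. We obtain
$$
R=\text{polynomial}-\frac{f_j(x_j(0)+\eta)+o(1)}{\sigma_j\kappa_j^2\,(t^*)^2}+O(L^{-4}|t^*|^{-2}),
$$
where the term $o(1)$ is holomorphic in $|\eta|\le c$. In the past the same calculation applies, but (\ref{green}) has the opposite sign.

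Let $t^*_\pm$ be the two derivatives and $t^*=\max|t_\pm^*|$. Redefine $\eta=t^*\xi$, and put $\varrho_\pm=t_\pm^*/t^*$, so that $L^{-0.52}\le|\varrho_\pm|\le1$. Equate the two expressions for $R$. On each of at most four subsets of ${\cal S}\cap\{|\eta|\le c\}$ we get
\begin{equation}\label{ident}
\sum_\pm c_\pm\varrho_\pm^{-2}\bigl[f_\pm(x_\pm+\varrho_\pm\eta)+o_\pm(\varrho_\pm\eta)\bigr]=\text{polynomial}+O(L^{-0.9}).
\end{equation}
Here $c_\pm\asymp1$ are positive, and the holomorphic functions $o_\pm$ tend to zero on a fixed disc.

{\it Step 3: the relation has few solutions.} We claim that the $L^{-1/3}$-neighbourhood of the set of solutions $\eta$ of (\ref{ident}) has length $o(1)$, uniformly.

Suppose not. Take a sequence $\eps\to0$ along which the parameters converge and the solution sets tend to an infinite set. Subtract from each bracket its Taylor polynomial of degree 2. Then both summands are bounded, and a summand with $\varrho\to0$ tends to zero. Interpolation at $n_*+1$ separated solutions shows that the polynomials are bounded. In the limit we get an identity of meromorphic functions: a single $f_b$, or a positive combination of two, is a polynomial after real affine changes of the arguments.

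By (\ref{kick}), $f_b$ has poles, with negative residues, exactly where one of the $e_k$ vanishes. So both summands must be present, and $\varrho_+\varrho_-<0$. Moreover, the set of energies $e_k$ of one crossing must be a negative multiple of that of the other.

Every crossing has infinitely many negative energies. A crossing between $G_1$ and $G_2$ has only one positive energy, so both crossings must involve $G_3$. For such a crossing the negative energies form an arithmetic progression. The positive ones do not, because $2\Th_1/\Th_3\notin\mathbb Z$ on $\calC$. This is a contradiction.

{\it Step 4: covering.} For $\xi\in{\cal S}$ let $r_i(\xi)=c/t^*$ be the radius associated with the $i$th pair. Then $r_{i+1}\le L^{-1/2}r_i$. Let $O_i$ be the union of the intervals of radius $r_i(\xi)/10$ about the points of ${\cal S}$.

By Vitali's lemma there is a disjoint subfamily such that every interval meets a selected one of at least half its radius. If the selected interval has centre $\xi_0$, the centres assigned to it are within $r_i(\xi_0)$ of $\xi_0$. By Step 3, their intervals of the next generation cover a length $o(r_i(\xi_0))$. Hence $|O_{i+1}|\le o(1)|O_i|$, and $|{\cal S}|\le C\,o(1)^{\lfloor r/10\rfloor-1}$. Sum over the selections, and integrate over the segments in both coordinate directions.
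\end{proof}

\subsection{Independence across an expanding segment}

\begin{lemma}\label{bridge}
If $\delta_0$ is small enough, there are constants $A_0,\Lambda_1$ with the following property. Let $m\ge N$ and $n\ge A_0m$. Let ${\cal A}$ be the event that $(X(-m,0),X(0,m))$ lies in a given set, and ${\cal B}$ the event that $X(n,n+m)$ lies in a given set. Define ${\cal A}',{\cal B}'$ by replacing these sets with their $L^{-m}$-neighbourhoods. Then
$$
\PP\bigl({\cal A}\cap{\cal B}\cap\{X(0,n)\le\delta_0\}\bigr)\le\Lambda_1\PP({\cal A}')\,\PP({\cal B}').
$$
\end{lemma}

\begin{proof}
A change of $z_0$ by $L^{-Cm}$ changes $X(-m,0)$ and $X(0,m)$ by less than $L^{-m}/2$. Indeed, if $X<1$ for one of the two points, then $\sum w\le2m$ along its trajectory. The two trajectories and their derivatives then stay exponentially close. The functions $r$ and $u$ are Lipschitz with constants $1$ and $L^{CN}$.

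Consider a point of the event. Choose a coordinate vector at $z_0$ that is expanded by at least $\|M_{0,n}\|/2$, and a similar vector at $z_n$ for reversed time. There are four choices; fix one. All but $\delta_0n$ times have $u<1$. So at least a third of the times $i\in[n/3,2n/3]$ start mixing segments. By the Pliss lemma, for at least $n/10$ of these, $i$ is hyperbolic for the first vector and $i+N+1$ is hyperbolic for the second. By averaging over $i$, it suffices to bound the probability that all this occurs for one given $i$. Renumber the times so that this mixing segment has cells $K_0=K$ and $K_{N+1}=K'$.

The images of the lines parallel to the first vector form a foliation. By Lemma~\ref{curves}, the leaf through our point contains a graph $x_{-1}=G(x_0)$ over $J$ in $K$. Its preimage has length at most $L^{-n/4}$, so the whole graph lies in ${\cal A}'$. Label it by the value of $G$ at the midpoint of $J$.

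Preservation of area shows that the distance between neighbouring leaves is inversely proportional to $|dz/d\xi|$. This is constant along a graph up to a factor $1+o(1)$. Therefore the labels that occur have measure at most $3\,\PP({\cal A}'|K)$. In the same way we get graphs $x_{N+1}=\tilde G(x_N)$ in $K'$, whose labels have measure at most $3\,\PP({\cal B}'|K')$.

On a cylinder, $x_0$ and $x_N$ are functions of $(x_{-1},x_{N+1})$ with derivatives $o(1)$. By contraction, each pair of labels belongs to at most one point of the cylinder. The map from $(x_{-1},x_{N+1})$ to the labels has Jacobian $1+o(1)$. So the event occupies a fraction at most $C\,\PP({\cal A}'|K)\PP({\cal B}'|K')$ of the cylinder, with an absolute constant $C$. Sum over the cylinders by Lemma~\ref{mixing}(a), and then over $K$ and $K'$.
\end{proof}

\section{Positive Lyapunov exponents}\label{exponents}

Let $A\ge\max(2A_0+4,\,4/\delta_0,\,100)$ be a power of 2. We call the numbers $n_0A^k$, where $n_0=AN$ and $k\ge0$, {\it scales}. In this section the constants do not depend on $p_0$ or on the scale.

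\begin{lemma}\label{all}
If $p_0$ and $\eps$ are small enough, then $\calE_n\le Cp_0$ for every scale $n$.
\end{lemma}

\begin{proof}
{\it Step 1: joining intervals.} Let $\ell(i,j)\le y$ and $\ell(j,k)\le y$, where $y\ge1$. Suppose that $j$ is not $r$-critical for $r=\lceil y/\delta_0\rceil$. Then
\begin{equation}\label{glue}
\ell(i,k)\le3r\le Ay .
\end{equation}
If one of the intervals is shorter than $r$, it adds at most twice its cost to the loss, and (\ref{glue}) follows. Otherwise let $\zeta_-,\zeta_+$ be the most contracted unit vectors of $M_{j,i}$ and $M_{j,k}$. Then
\begin{equation}\label{angle}
\|M_{i,k}\|\ge\|M_{j,i}\|\,\|M_{j,k}\|\,|\zeta_-\wedge\zeta_+| .
\end{equation}
We have $|M_{j,j+r}\zeta_+|\le\|M_{j+r,k}\|/\|M_{j,k}\|\le L^{-(1-\delta_0)r}$, and the same bound holds for $\zeta_-$ in the past. If $|\zeta_-\wedge\zeta_+|\le L^{-(2+2\delta_0)r}$, then $j$ would be $r$-critical. So (\ref{angle}) gives (\ref{glue}).

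Put $\delta=\delta_0A^{-4}$ and $\delta_1=\delta A^{-A^2-1}$. We argue by induction. Assume that $\calE_n$ is less than a small constant. By superadditivity, $\calE_m\le\calE_n$ if $m$ divides $n$.

{\it Step 2: intermediate losses are rare.} Let $Am\le n$ be a scale. Put $\phi(X)=X-X^2/4$ and
$$
\Delta_m=\EE\phi(X(0,Am))-\EE\phi(X(0,m)).
$$
The sum of the $\Delta_m$ over these $m$ is at most $\calE_n$. Let $X',X''$ be the values of $X$ on the halves of an interval, and $\bar X$ their mean. Then $X\ge\bar X$ and
$$
\phi(X)-\tfrac12\bigl(\phi(X')+\phi(X'')\bigr)\ge\tfrac12(X-\bar X)+\tfrac1{16}(X'-X'')^2 .
$$
Therefore, outside an event of probability $C\Delta_m$, all the values $X(km,(k+1)m)$, $0\le k<A$, are within $\delta_1/20$ of $X(0,Am)$.

For $0\le t\le\delta_1/5$, let $P_m(t)$ be the probability that $\delta_1/2-t\le X(0,m)\le\delta_0/4+t$. If this happens outside the event above, then $X(m,(A-1)m)\le\delta_0$ and $X((A-1)m,Am)\ge\delta_1/5$. Lemma~\ref{bridge} gives
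$$
P_m(t)\le C\Delta_m+\frac{10\Lambda_1\calE_n}{\delta_1}P_m(t+L^{-m})\le C\Delta_m+\tfrac12P_m(t+L^{-m}).
$$
After $m$ iterations we get $P_m(0)\le C\Delta_m+2^{-m}$. Consequently
\begin{equation}\label{boundary}
\PP\bigl(X(-m,0)\ge\delta_1/2,\ X(0,m)\le\delta_0/5\bigr)\le C\Delta_m+2^{-m},
\end{equation}
because on this event either $X(-m,0)\le\delta_0/4$ or the two values differ by at least $\delta_0/20$.

{\it Step 3: most steps lie in expanding intervals of every scale.} Say that a step is covered at scale $n'$ if it lies in an interval of length $n'$ with loss at most $\delta n'$. Suppose that step 0 is covered at a scale $n'\le n$ but not at scale $An'$. Put $m=n'/A$. Suppose also that no time within $3An'$ of 0 is $r$-critical with $r\ge\delta_1m$. By Lemma~\ref{cancel}, the probabilities of the exceptions add up to $o(1)$ over all scales.

Divide time into windows $[km,(k+1)m]$, and call a window clean if $X\le\delta_1$ on it. By (\ref{glue}), a run of at most $A^2$ clean windows has loss at most $\delta n'$. Take the last grid point in the covering interval. If the next $A^2$ windows were clean, then (\ref{glue}) would cover step 0 at scale $An'$. So one of them is not clean. The same holds on the left.

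Let $[i,j]$ be the interval between the nearest such windows. Then $j-i\ge n'-2m\ge A_0m$. Two applications of (\ref{glue}) give $\ell(i,j)\le A^2\delta n'\le\delta_0m/10$. In particular
$$
X(i-m,i)>\delta_1,\qquad X(i,i+m)\le\delta_0/10,\qquad X(j,j+m)>\delta_1 .
$$
The number of possible pairs $i,j$ is bounded. By Lemma~\ref{bridge} and (\ref{boundary}), the probability of this situation is at most $C(\Delta_m+2^{-m})\calE_n$.

Let $U$ be the set of steps that are not covered at some scale up to $An$. Summing over the scales, we get
\begin{equation}\label{uncovered}
\PP(0\in U)\le\calE_{n_0}/\delta+C\calE_n^2+o(1).
\end{equation}

{\it Step 4: the loss at the next scale.} Call a time $i\in n_0\mathbb Z$ {\it light} if:
\begin{itemize}
\item $\ell_i:=\ell(i-n_0,i+n_0)\le n_0/20$;
\item the mean of $1_U(k)+\omega_k-1$ over every interval with endpoint $i$ is at most $\delta$;
\item for every scale $n'$, no time within $n'$ of $i$ is $r$-critical with $r\ge\delta n'$.
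\end{itemize}
By the maximal ergodic theorem, (\ref{uncovered}) and Lemma~\ref{cancel}, a time fails to be light with probability at most $C(\calE_{2n_0}+\calE_n^2)+o(1)$.

Let $i$ be light and let $n'\le An$ be a scale. Take the rightmost interval that covers step $i$ at this scale, and let $j$ be its right end. Let $k$ be the first step in $[j,i+n')$ that is not in $U$, or $k=i+n'$ if there is none. The cost of $[j,k]$ is at most $\delta n'$. If $k<i+n'$, an interval covering step $k$ starts after $i$, so it contains $[k,i+n']$. Thus $\ell(j,i+n')\le3\delta n'$, and (\ref{glue}) gives $\ell(i,i+n')\le3A\delta n'$. The past is treated in the same way. Therefore
$$
\ell(i,i+k)\le k/20,\qquad\ell(i-k,i)\le k/20\qquad(n_0\le k\le An).
$$

Put $k'=\max(n_0,\lceil k/2\rceil)$. The most contracted vector of $M_{i,i+k}$ is not expanded by $M_{i,i+k'}$. So it is within an angle $CL^{-0.95k'}$ of the most contracted vector of the latter. By repeated halving, it is within $CL^{-0.95n_0}$ of that of $M_{i,i+n_0}$. The same holds in the past. On the other hand,
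$$
\|M_{i-n_0,i+n_0}\|\ge L^{-\ell_i}\|M_{i,i-n_0}\|\,\|M_{i,i+n_0}\|,
$$
so the contracted vectors of $M_{i,i\pm n_0}$ make an angle at least $L^{-\ell_i}/2$. By (\ref{angle}), joining two intervals with lengths between $n_0$ and $An$ at a light time adds at most $\ell_i+1$ to the sum of their losses.

Cut $[0,An]$ at its light times. In a part longer than $n_0$, every block of length $n_0$ has an endpoint that is not light. Bound the loss of such a part by its cost. Taking expectations, we obtain
$$
\calE_{An}\le C(\calE_{2n_0}+\calE_n^2)+o(1),
$$
uniformly in the scale. With (\ref{initial}), this closes the induction for small $p_0$.
\end{proof}

Let $\lambda(z)$ be the upper Lyapunov exponent of $M$; it exists by Lemma~\ref{weights}. We have $\lim\calE_n=\EE\,\omega_0-\EE\lambda/\ln L$. The ratio $\lambda/\ln L$ does not exceed the time average of $\omega_k$, where $\omega_k\ge1$ and $\EE\,\omega_0\le1+Cp_0$. Since $p_0$ is arbitrary,
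\begin{equation}\label{lyap}
\EE\,\bigl|\lambda/\ln L-1\bigr|\to0\qquad\text{as }\eps\to0 .
\end{equation}

\section{The chaotic sea}\label{sea}

\begin{lemma}\label{giant}
The map $M$ has an ergodic component of probability $1-o(1)$.
\end{lemma}

\begin{proof}
Otherwise, along a sequence $\eps\to0$, there are invariant sets ${\cal I}$ whose probabilities tend to a limit in $(0,1)$. We show that the indicator of ${\cal I}$ is almost constant on larger and larger sets.

{\it Cells.} By Lemma~\ref{all}, the defect of the unstable direction has mean $O(p_0)$. By the maximal ergodic theorem, outside a set of probability $O(p_0)$, the time 0 is hyperbolic for this direction from every starting time $-n$. Apply Lemma~\ref{curves} and let $n\to\infty$. The graphs have a limit whose points approach the given trajectory exponentially in the past. So the unstable manifold contains a graph $x_{-1}=G(x_0)$ over $J$ with $G'=o(1)$. Likewise the stable manifold contains a graph $x_0=\tilde G(x_{-1})$ over $J$.

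For two such points of one cell, the unstable manifold of each crosses the stable manifold of the other transversally. These are sections of Pesin manifolds of the analytic system (\ref{sys}), so they belong to absolutely continuous laminations \cite{Pes,BP}. By Hopf's argument, almost all such points of a cell lie in one ergodic component. Since $p_0$ is arbitrary, $1_{\cal I}$ agrees with a function $\iota(K_0)$ of the cell with probability $1-o(1)$. By invariance, $\iota(K_0)=\iota(K_1)$ with probability $1-o(1)$.

{\it Intervals of length $O(\eps L)$.} Restrict $b_0$ to a compact set without symmetric times and without points of $Z$. The cells with a given pair of types are then spaced at distances of order 1 in $Y$, and $Y$ varies by $O(1)$ in each. By (\ref{phase}), the part $1/4\le x_0\le3/4$ of a cell leads to a range of about $L$ consecutive cells, each with conditional probability of order $1/L$.

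Take two cells that end in crossings of the same type, with values of $Y$ within $cL$ of each other. They share a fixed proportion of these successors. Hence $\iota$ takes the same value on all but a fraction $o(1)$ of such pairs. Recall that $\tau/\eps-Y=O(L)$, and pass along overlapping intervals. We find that, for each fixed $R$, the function $1_{\cal I}$ agrees with probability $1-o(1)$ with a function of the type and of $\lfloor\tau/(R\eps L)\rfloor$.

{\it Intervals of fixed length.} Fix $\eta>0$. Choose $B$ so that (\ref{start}), (\ref{end}) have probability at least $1-\eta$. Divide the time circle into intervals of length $r\ll\eta/B$. Take two points with law $\PP$ that have the same type and the same interval, and are otherwise independent.

By Lemma~\ref{chain}(c) and Lemma~\ref{tv}, the conditional laws of their words of length $N$, given their cells, are at mean distance $O(\eta)+o(1)$. So we can resample the two points within their cells, keeping both marginal laws, in such a way that the words agree with probability $1-O(\eta)$. By Lemma~\ref{chain}(a), the times of their $N$th crossings then differ by at most $C(B)\eps L$, with probability $1-O(\eta)$. For large $R$ they lie in the same interval of length $R\eps L$ with probability $1-O(\eta)$. By the previous step and invariance, $\iota$ takes the same value on the two initial cells with probability $1-O(\eta)$.

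Pass to a weak limit $\bar\iota(b)$ of the conditional probabilities $\PP({\cal I}|b)$. Letting $r\to0$ and then $\eta\to0$, we see that $\bar\iota$ takes only the values 0 and 1. Hence $1_{\cal I}-\bar\iota(b)\to0$ in probability. The pair $(b_0,b_1)$ converges in law to one step of the chain, and its marginals converge in total variation. So $\bar\iota$ is invariant for the chain. By C) it is constant, which contradicts the choice of ${\cal I}$.
\end{proof}

{\bf Proof of the theorem.} Let $\Sigma_*$ be the component given by Lemma~\ref{giant}. Let $\Omega_\eps$ be the section $\tau=0$ of the union of the trajectories through $\Sigma_*$. The flow is ergodic on this union, so $F_\eps$ is ergodic on $\Omega_\eps$.

The area of $\Omega_\eps$ is the integral of the slow return time over $\Sigma_*$ with respect to the flux measure. For a tame step this time is $g(\tau)-\tau+o(1)$. Each point of $D$ lies on exactly one arc, so
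$$
|\Omega_\eps|\ge\sum_{\text{types}}\int(g(\tau)-\tau)\,\sigma\,d\tau-o(1)=|D|-o(1).
$$
On the other hand, $\Omega_\eps$ lies in the section of $W_\eps$, which tends to $\overline D$. This proves assertions 1 and 2.

By (\ref{lyap}), the exponent of $M$ on $\Sigma_*$ is $(1+o(1))\ln L$. The mean number of returns per period is the flux through $\Sigma_*$ divided by $|\Omega_\eps|$, that is, $Q/|D|+o(1)$. The product of these two numbers is $\lambda_\eps$, which proves assertion 3. \qed

\end{document}
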